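# Edge exponent of the impurity Green's function of a one-dimensional Fermi gas at arbitrary impurity mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** An impurity of any finite mass is coupled to a one-dimensional ideal Fermi gas through a contact potential or a smooth potential of finite range, of any sign and strength. We prove that the edge exponent of its zero-momentum Green's function is $\alpha=Q^2/2$, where $Q$ is the derivative of the polaron energy with respect to the Fermi energy. For almost every density, the imaginary-time Green's function and the integrated spectral function obey the corresponding power laws up to constant factors. For all but countably many densities, the quasiparticle residue is $N^{-\alpha+o(1)}$. The proof uses neither integrability nor a small parameter.

## 1. Introduction

Let $N$ spin-up fermions and one spin-down impurity move on a ring of length $L$ with the Hamiltonian

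$$
H=\int dx\,\big(\partial_x\psi_\uparrow^\dagger\partial_x\psi_\uparrow+\kappa\,\partial_x\psi_\downarrow^\dagger\partial_x\psi_\downarrow\big)+\iint dx\,dx'\,V(x-x')\,\psi_\uparrow^\dagger(x)\psi_\uparrow(x)\psi_\downarrow^\dagger(x')\psi_\downarrow(x').\tag{1.1}
$$

Here $\kappa>0$ is the ratio of the fermion mass to the impurity mass. The potential $V$ is either $2c\,\delta$ with $c\in\mathbb R$, or a real smooth function with compact support. We take $N$ odd, write $n=N/L$ and $E_F=\pi^2n^2$, and measure energies from that of the Fermi sea $\Omega$. The impurity Green's function at zero momentum and imaginary time is

$$
G_N(\tau)=\int_0^Ldx\,\langle\Omega|\psi_\downarrow(x)e^{-\tau H}\psi_\downarrow^\dagger(0)|\Omega\rangle=\int e^{-\tau\omega}\mathsf A_N(d\omega).\tag{1.2}
$$

The measure $\mathsf A_N$ is the spectral function. Its lowest point $E_N(n)$ is the polaron energy, and the weight $Z_N$ of this point is the quasiparticle residue. Symbols without the index $N$ denote limits as $N\to\infty$ at fixed $n$.

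We determine how (1.2) decays at long times. The answer is

$$
G(\tau)\asymp\tau^{-\alpha}e^{-\tau E},\qquad \mathsf A([E,E+\omega])\asymp\omega^{\alpha},\qquad Z_N=N^{-\alpha+o(1)},\qquad \alpha=\frac12\Big(\frac{\partial E}{\partial E_F}\Big)^2,\tag{1.3}
$$

where $\asymp$ means that the ratio is bounded above and below by positive constants. The precise statement is the Theorem in Sec. 4.

For $\kappa=1$ and a contact potential, the model was solved by McGuire [2]. Gamayun, Pronko and Zvonarev [1] expressed its Green's function through Fredholm determinants and proposed the study of its long-time asymptotics. At this solvable point the exponent was obtained from the Bethe Ansatz by Castella and Zotos [3]. The attractive case was studied numerically in [4], and Orso [5] recently derived the decay of its residue analytically. For a static impurity the decay of the residue is Anderson's orthogonality catastrophe [6], which is a one-body problem; see [7] for rigorous results.

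For unequal masses there is no general exact solution. Rosch and Kopp [8] and Castella [9] studied the exponent by effective actions, perturbation theory and numerics. Kamenev and Glazman [10] and Imambekov and Glazman [11] predicted that edge exponents in one-dimensional liquids are fixed by derivatives of the threshold energy; see also [12, 13]. Formula (1.3) is their prediction for a free host at zero momentum, see [10, Eq. (18)]. Those derivations assume an effective low-energy Hamiltonian. To our knowledge the prediction has not been proved for a mobile impurity away from the solvable point.

Our starting point is an exact identity, (3.2), for the logarithmic gradient $v$ of the interacting ground state relative to $\Omega$. It shows that $y_iv_i$, where $y_i$ is the position of a fermion relative to the impurity, is almost constant over all length scales. A Ward identity identifies the constant as $\partial E/\partial E_F$. Matching lower and upper bounds on $G_N$ then follow from two variational arguments.

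Several tools are borrowed. Equation (3.1) is of Helffer–Sjöstrand type [14], as used for log-gases in [15]. Our test functions are those of loop equations [16] and of [17]. The lower bound uses the transport inequality of [18] and the variational principle for Schrödinger bridges [19]. The upper bound uses exponential weights in the manner of [20, 21].

## 2. Ground state representation and the impurity problem

Until Sec. 4 we take $V$ smooth and rescale lengths so that $n=1$. Thus $L=N$, and we assume $N$ large. Constants in $\lesssim$ and $O(\cdot)$ depend only on $\kappa$, on the range of $V$, and on $\|V\|_1+\|yV'\|_1+\|y^2V''\|_1$. The exponent $\gamma>0$ may change from line to line. We write $|y|$ for the distance to the origin on the ring, and $\sigma(y)=(L/\pi)\sin(\pi y/L)$.

At zero total momentum, in coordinates $y_i$ relative to the impurity, (1.1) is $-\sum\partial_i^2-\kappa D^2+U$ up to a constant, with $D=\sum\partial_i$ and $U=\sum V(y_i)$. Write wave functions as $f\Omega$ with $f$ symmetric, and let $d\mu=|\Omega|^2dy\propto\prod_{i<j}\sigma(y_i-y_j)^2dy$. Then $H=-\mathcal L+U$ on $L^2(\mu)$, where

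$$
\int f_1\,\mathcal Lf_2\,d\mu=-\int\Gamma(f_1,f_2)\,d\mu,\qquad \Gamma(f_1,f_2)=\nabla f_1\cdot\nabla f_2+\kappa\,Df_1\,Df_2 .\tag{2.1}
$$

With $\Gamma(f)=\Gamma(f,\bar f)$ we have

$$
\mathcal E(f):=\int\Gamma(f)\,d\mu,\qquad h(f):=\mathcal E(f)+\int U|f|^2d\mu,\qquad G_N(\tau)=\int e^{-\tau H}1\,d\mu .\tag{2.2}
$$

Symmetric functions are class functions on the unitary group, where $\mathcal L$ is elliptic. Hence $e^{-\tau H}1$ is smooth and strictly positive. So is the ground state, which is simple, and this remains true when a smooth potential is added.

The occupation numbers of $f\Omega$ satisfy $\sum_{|k|>\pi}(k^2-\pi^2)n_k\le\mathcal E(f)$. Split the field operator at a momentum $k_0\ge2\pi$. The Pauli principle below $k_0$ and the Cauchy–Schwarz inequality above $k_0$ bound the one-particle density:

$$
n_f(y)\lesssim k_0\|f\|^2+\mathcal E(f)/k_0 .\tag{2.3}
$$

Thus $U$ is infinitesimally form bounded, uniformly in $N$.

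Changing the density from $1$ to $a$ amounts to replacing $V$ by $V_a=a^{-2}V(\cdot/a)$ and multiplying energies by $a^2$. In $L^1$ we have $V_a=V-(a-1)(2V+yV')+O((a-1)^2)$. By (2.3), $E_N$ and $E_N'$ are bounded and $E_N''$ is bounded above, locally uniformly in the density. Moreover,

$$
2\pi^2Q_N:=E_N'(1)=2E_N-\bar{\mathcal V},\qquad \mathcal V=\sum_i(2V+yV')(y_i),\tag{2.4}
$$

where $\bar{\mathcal V}$ is the ground state mean of $\mathcal V$.

We shall assume that, for some $K\ge0$ and $0\le\varepsilon<1$,

$$
E_N(a)\ge E_N(1)+E_N'(1)(a-1)-\varepsilon|a-1|-K(a-1)^2,\qquad |a-1|\le\tfrac12 .\tag{2.5}
$$

Sec. 4 shows that this holds at the densities we need. Using $f$ as a trial state for $V_{1\pm\delta}$ gives, for $0<\delta\le\frac12$,

$$
\Big|\int(\mathcal V-\bar{\mathcal V})|f|^2d\mu\Big|\lesssim\delta^{-1}\big(h(f)-E_N\|f\|^2\big)+\big(\varepsilon+(1+K)\delta\big)\|f\|^2.\tag{2.6}
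$$

Put $e(s)=\varepsilon+(1+K)s^{-\gamma}$ and $\Delta=1+K^2+\varepsilon\log N$, so that $\int_1^Le(s)\,ds/s\lesssim\Delta$.

**Proposition.** *Under (2.5), for all $\tau\ge1$,*

$$
\big|\log G_N(\tau)+\tau E_N+\tfrac12Q_N^2\log\min(\tau,N)\big|\lesssim\Delta .\tag{2.7}
$$

The proof occupies Sec. 3, where we write $Q=Q_N$. We now introduce the objects it needs. For $z=x+it$ with $t>0$, set

$$
u_z(y)=\frac{2\pi i/L}{e^{2\pi i(y-z)/L}-1},\qquad M^{(k)}(z)=\sum_i\partial_y^ku_z(y_i).\tag{2.8}
$$

Abbreviate $u_t=u_{it}$, $M_t=M(it)$ and $\eta_t=\operatorname{Re}u_t$. The function $\eta_t$ is odd, and $u_t'=i\partial_tu_t$. Since $\operatorname{Im}u_z+\pi/L$ is $\pi$ times the periodic Poisson kernel,

$$
|\partial_y^ku_z|\lesssim(t+|y-x|)^{-k-1},\qquad \sum_i\frac{t}{t^2+|y_i-x|^2}\le\pi+\operatorname{Im}M(z).\tag{2.9}
$$

Fourier series give

$$
u_t(0)=i\mathfrak a(t),\quad\int u_su_t=0,\quad\int\bar u_su_t=2\pi\mathfrak a(s+t),\quad\mathfrak a(t)=\frac{2\pi/L}{e^{2\pi t/L}-1}=\frac1t+O\Big(\frac1L\Big).\tag{2.10}
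$$

For a function $\xi$ on the ring, let $D_\xi=\sum\xi(y_i)\partial_i$. Define $\operatorname{div}\xi$ by $\int(D_\xi f+f\operatorname{div}\xi)\,d\mu=0$. We show in the Appendix that

$$
\operatorname{div}u_z=-2\pi iM(z)-M(z)^2 .\tag{2.11}
$$

We shall also perturb $H$ by a potential $W$ attached to a scale $s$. Either $W=0$ and $1\le s\le L$, or

$$
W=-b\operatorname{Im}M_s-b'(\operatorname{Re}M_s)^2,\qquad |b|,|b'|\lesssim1,\quad s_0\le s\le L,\tag{2.12}
$$

where $s_0$ is a large constant. Let $g=e^\varphi$ be the normalized ground state of $H+W$ and $E_W$ its energy. Let $\mathbb E$ denote the mean in $\nu=g^2\mu$, and put

$$
v_i=\partial_i\varphi,\qquad p=\sum_iv_i,\qquad \mathcal F_R=\mathbb E\sum_{|y_i|>R}v_i^2 .
$$

Thus $\Gamma(\varphi)=|v|^2+\kappa p^2$, and $\mathbb E[pF]=-\frac12\mathbb E\,DF$ for every smooth $F$.

We write $X=O_*(a)$ if $\mathbb E[(1+\Gamma(\varphi))|X|^k]\lesssim_ka^k$ for every $k$. Such bounds can be multiplied, and $\Gamma(\varphi)^{1/2}O_*(a)$ has $L^2(\nu)$ norm $O(a)$.

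**Lemma 1.** *Let $\operatorname{Im}z=t\ge\frac12$. For $\psi$ of bounded variation on the ring and $\lambda\ge1$, put $q=\lambda^{-1/2}\|\psi\|_1+\lambda\operatorname{Var}\psi$.*

*(a) For every real symmetric $f$,*

$$
t\int|M(z)|^2f^2d\mu+q^{-1}\int\Big|\sum\psi(y_i)-\int\psi\Big|f^2d\mu\lesssim\mathcal E(f)+\|f\|^2 .
$$

*(b) We have $h(g)-E_N\lesssim s^{-1/2}$, and for symmetric $f$,*

$$
\mathbb E\,|f|^2\Gamma(\varphi)\lesssim\mathbb E\big[|f|^2+\Gamma(f)\big].\tag{2.13}
$$

*(c) $M(z)=O_*(t^{-1/2})$ and $\sum\psi(y_i)-\int\psi=O_*(q)$.*

*(d) $\mathbb E|M(z)|^2\lesssim t^{-1}(\mathcal F_R+R/t)$ for $1\le R\le t$.*

The proof is in the Appendix. By (2.9) and (c), $\sum_i(t+|y_i|)^{-a}=O_*(t^{1-a})$ for $a>1$.

Let $\mathcal G_r$ be the event that, for all $t\in[r,L/2]$, each of the arcs $(0,t)$ and $(-t,0)$ contains a number of particles within $t^{3/4}$ of $t$. Part (c) with $\lambda=t^{2/3}$ and a union bound give

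$$
\mathbb E\big[(1+\Gamma(\varphi))1_{\mathcal G_r^c}\big]\lesssim_kr^{-k}\quad\text{for every }k.\tag{2.14}
$$

Hence $\mathcal G_r^c$ can be ignored in the mean of any quantity bounded by $r^C(1+\Gamma(\varphi))O_*(1)$. On $\mathcal G_r$, integration by parts gives

$$
\Big|\sum\psi(y_i)-\int\psi\Big|\lesssim\int(r+|y|^{3/4})\,|d\psi(y)| .\tag{2.15}
$$

## 3. Finite volume calculations

### 3.1. An identity for the gradient

The eigenvalue equation reads $\mathcal L\varphi+\Gamma(\varphi)=U+W-E_W$. Its derivative in $y_i$ is

$$
\mathcal Lv_i+2\Gamma(\varphi,v_i)-2\sum_{j\ne i}\frac{v_i-v_j}{\sigma(y_i-y_j)^2}=\partial_i(U+W).\tag{3.1}
$$

The operator $\mathcal L+2\Gamma(\varphi,\cdot)$ is symmetric in $L^2(\nu)$, with form $-\mathbb E\Gamma$.

Let $\zeta(y)=\frac L{2\pi i}(e^{2\pi iy/L}-1)$, $\zeta_i=\zeta(y_i)$ and $a_i=\zeta_iv_i$. Then $|\zeta|\asymp|y|$, $|\zeta'|=1$ and $|\zeta_i-\zeta_j|=|\sigma(y_i-y_j)|$. We have the two identities

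$$
\Gamma(|\zeta_i|^2v_i,v_i)=\Gamma(a_i)-(1+\kappa)v_i^2,\qquad(|\zeta_i|^2v_i-|\zeta_j|^2v_j)(v_i-v_j)=|a_i-a_j|^2-|\zeta_i-\zeta_j|^2v_iv_j .
$$

Multiplying (3.1) by $|\zeta_i|^2v_i$, summing over $i$ and averaging therefore gives

$$
\mathbb E\sum_i\Gamma(a_i)+2\,\mathbb E\sum_{i<j}\frac{|a_i-a_j|^2}{|\zeta_i-\zeta_j|^2}=\mathbb E\Big[\kappa|v|^2+p^2-\sum_i|\zeta_i|^2v_i\,\partial_i(U+W)\Big].\tag{3.2}
$$

Put $\mathfrak b_i=|\zeta_i|^2\Gamma(v_i)+v_i^2$ and

$$
B=1+\mathbb E\sum_i\mathfrak b_i+\mathbb E\sum_{i<j}\frac{|a_i-a_j|^2}{|\zeta_i-\zeta_j|^2}.
$$

**Lemma 2.** *We have $B\lesssim s^{1/2}$, and $B\lesssim1$ if $W=0$. For $t\ge s$,*

$$
\mathbb E\sum_i\min(1,|y_i|/t)\,v_i^2\lesssim t^{-\gamma},\qquad\mathbb E|D_{u_t'}\varphi|^2\lesssim t^{-3-\gamma},\qquad M_t^{(k)}=O_*(t^{-k-1/2-\gamma}).\tag{3.3}
$$

*In the last bound, $\gamma$ may depend on the order of the moment.*

*Proof.* Because $\kappa>0$, the first two terms on the right of (3.2) are $\lesssim\mathbb E\Gamma(\varphi)\lesssim1$. The term with $U$ is also bounded, since $y^2V'$ is bounded and has compact support.

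For the term with $W$, note that $\partial_iW=\operatorname{Re}[(ib-2b'\operatorname{Re}M_s)u_s'(y_i)]$. The addition formula for the sine gives

$$
|\zeta|^2u_s'=-\Big(e^{-\pi s/L}+\frac{iL}\pi\sinh\frac{\pi s}L\;u_s\Big)^2=-e^{-2\pi s/L}+O\Big(\frac s{s+|y|}\Big).
$$

This term is therefore $O_*(1)(|p|+s^{1/2}|v|)$, and the bounds on $B$ follow.

For dyadic $t\le L$, let $\bar a_t$ be the average of $a_i$ over $|y_i|\le t$. Let $B_t$ be the sum of $|a_i-a_j|^2/|\zeta_i-\zeta_j|^2$ over $|y_j|\le t/2<|y_i|\le t$. Then $\sum_t\mathbb EB_t\le B$. On $\mathcal G_r$, for $r\ge16$ and $t\ge2r$, Jensen's inequality gives

$$
\frac1t\sum_{t/2<|y_i|\le t}|a_i-\bar a_{t/2}|^2+|\bar a_t-\bar a_{t/2}|^2\lesssim B_t .\tag{3.4}
$$

For dyadic $r$ we also have $|\bar a_r|^2\lesssim r|v|^2$ on $\mathcal G_r$, so $|\bar a_t|^2\lesssim r|v|^2+\log t\sum_{t'}B_{t'}$. Take $r\asymp R^{1/9}$, use $v_i^2\asymp|a_i|^2/|y_i|^2$, and sum over the shells beyond $R$. With (2.14) this gives

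$$
\mathcal F_R\lesssim(r+B\log R)/R\lesssim BR^{-8/9}.
$$

For $R=t^{3/4}$ and $t\ge s/2$ we get $\mathcal F_R\lesssim t^{-1/6}$.

The first two bounds in (3.3) follow by splitting the sums at $|y_i|=R$ and using (2.9). Lemma 1(d) gives $\mathbb E|M(z)|^2\lesssim t^{-1-\gamma}$ for $\operatorname{Im}z=t\ge s/2$. The weight $\Gamma(\varphi)$ is inserted by (2.13), since $\Gamma(M)=O_*(t^{-2})$. Interpolation with Lemma 1(c), followed by Cauchy's formula, gives the last bound. ∎

### 3.2. The Ward identity

For $t\ge s$, let

$$
\xi=u_t-u_t(0),\qquad c_t=t^2u_t'(0)\in(0,1],\qquad J_t=t^2D_{u_t'}\varphi-c_tp .
$$

By (2.9), both $t|\xi|$ and $t^2|u_t'-u_t'(0)|$ are $\lesssim|y|/(t+|y|)$. Hence

$$
\Gamma(J_t)+t^2\,\Gamma(D_\xi\varphi)\lesssim\Theta_t^2,\qquad\Theta_t:=\sum_i\frac{\mathfrak b_i^{1/2}}{t+|y_i|},\qquad\mathbb E\Theta_t\lesssim(B/t)^{1/2}.\tag{3.5}
$$

**Lemma 3.** *For every smooth symmetric $F$,*

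$$
\begin{aligned}2\pi i\,\mathbb E[FJ_t]={}&c_t\,\mathbb E[F(2E_W-2W-\mathcal V)]-t^2\mathbb E[FD_\xi W]-t^2\mathbb E\Gamma(F,D_\xi\varphi)\\&+\kappa\,\mathbb E[J_t\,DF-F\,DJ_t]+O\big(t^{-\gamma}(\mathbb E|F|^2)^{1/2}+(\mathbb E\Gamma(F))^{1/2}\big).\end{aligned}\tag{3.6}
$$

*Proof.* Multiply (3.1) by $F\xi(y_i)$, sum and average. Integrate the resulting term $F\xi'(y_i)\partial_iv_i$ by parts, and use

$$
\partial_i\operatorname{div}\xi=\xi''(y_i)+2\xi'(y_i)\,\partial_i\log|\Omega|-2\sum_{j\ne i}\frac{\xi(y_i)-\xi(y_j)}{\sigma(y_i-y_j)^2}.
$$

The result is the exact identity

$$
\begin{aligned}\mathbb E\Gamma(F,D_\xi\varphi)=\mathbb E\Big[&2\sum_i\xi'(y_i)v_i(Fv_i+\partial_iF)+\kappa\big(DF\,D_{\xi'}\varphi-F\,DD_{\xi'}\varphi+F\,D_{\xi''}\varphi\big)\\&+F\,\nabla\varphi\cdot\nabla\operatorname{div}\xi-FD_\xi(U+W)\Big].\end{aligned}\tag{3.7}
$$

Multiply it by $t^2$. In the first line write $t^2\xi'=c_t+\chi$, where $|\chi|\lesssim\min(1,|y|/t)$. The constant part contributes

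$$
2c_t\,\mathbb E[F\Gamma(\varphi)+\Gamma(\varphi,F)]=2c_t\,\mathbb E[F(E_W-U-W)].
$$

The recoil terms containing $\chi$ give $\kappa\,\mathbb E[J_tDF-FDJ_t]$.

The other terms of the first line are errors. Indeed, $\mathbb E|F|\sum|\chi(y_i)|v_i^2$ is bounded by the Cauchy–Schwarz inequality, (2.13) and (3.3). Also $\mathbb E\sum|\chi(y_i)v_i\partial_iF|\lesssim(\mathbb E\Gamma(F))^{1/2}$, and $t^2D_{\xi''}\varphi=O_*(t^{-1/2})|v|$.

In the second line, $t^2D_\xi U=c_t\sum y_iV'(y_i)+O_*(1/t)$. Constants have zero divergence, so (2.11) gives

$$
t^2\,\nabla\varphi\cdot\nabla\operatorname{div}\xi=-2\pi i(J_t+c_tp)-2t^2M_tD_{u_t'}\varphi .
$$

The last term is $O_*(t^{-\gamma})|v|$ by (3.3). Finally, $\mathbb E[Fp]=-\frac12\mathbb E\,DF$ is also an error. ∎

**Lemma 4.** *With $b=0$ in the case $W=0$,*

$$
\mathbb E\operatorname{Im}M_s=-\frac Qs+\frac b{4\pi s}+O\Big(\frac{e(s)}s+\frac1L\Big),\qquad E_W=E_N+\frac{bQ}s-\frac{b^2}{8\pi s}+O\Big(\frac{e(s)}s+\frac1L\Big).\tag{3.8}
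$$

*Proof.* Take $F=1$ in (3.6). By (2.11) and (3.3),

$$
\mathbb EJ_t=-\tfrac12t^2\,\mathbb E\operatorname{div}u_t'=\pi it^2\,\mathbb EM_t'+O(t^{-\gamma}).
$$

Lemma 1(b) and (2.6) with $\delta\asymp s^{-1/4}$ give $\mathbb E[2E_W-2W-\mathcal V]=2\pi^2Q+O(e(s))$. By (3.5), $\mathbb E|DJ_t|\lesssim t^{-1/4}$.

The functions $\xi\operatorname{Im}u_s'$ and $\xi\eta_s'$ have $L^1$ norm $\lesssim t^{-2}\log(2t/s)$ and variation $\lesssim t^{-2}/s$. Lemma 1(c) with $\lambda=s^{2/3}$, together with (2.10), gives

$$
\mathbb ED_\xi W=\pi b\,u_{t+s}'(0)+O\big(s^{-1/3}t^{-2}\log(2t/s)\big).
$$

Consequently

$$
\mathbb EM_t'=-Qu_t'(0)+\frac b{2\pi}u_{t+s}'(0)+O\big(e(s)t^{-2}\log(2t/s)\big).
$$

Integrating over $t\ge s$ proves the first formula. For the second, apply the Hellmann–Feynman theorem to $H+\theta W$, $0\le\theta\le1$. The term $(\operatorname{Re}M_s)^2$ contributes $O(s^{-1-\gamma})$ by (3.3). ∎

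### 3.3. The shape of the polaron cloud

In Secs. 3.3–3.5 we take $W=0$. The next lemma says that $v_i$ is close to $Q/y_i$ on all scales.

**Lemma 5.** *Let $w_i=v_i-Q(\eta_1-\eta_L)(y_i)$. Then, summing over dyadic $t\le L$,*

$$
\sum_t\mathbb E\Big[t\sum_{t/8<|y_i|\le8t}w_i^2+\Big(\sum_{|y_i|>t}w_i\Big)^2\Big]\lesssim\Delta .\tag{3.9}
$$

*Proof.* For each $t$, let $r$ be the least dyadic number with $r\ge t^{1/2}$. We first show that $X_t=J_t+i\pi c_tQ$ satisfies

$$
\sum_t\mathbb E|X_t|^2\lesssim\Delta .\tag{3.10}
$$

Let $\mathcal N=\sum|M_{t'}|^2$, summed over dyadic $t'\in[r,L]$. Let $\vartheta\in[0,1]$ be a smooth function of $\mathcal N$ that equals $1$ for $\mathcal N\le1$ and $0$ for $\mathcal N\ge2$. Since $\mathcal N=O_*(1/r)$, the event $\mathcal N>1$ obeys (2.14). Also $\Gamma(\vartheta)\lesssim1_{\mathcal N>1}$, and $|X_t|^2\le t(1+\Gamma(\varphi))O_*(1)$.

Where $\mathcal N\le2$, (2.9) shows that $O(t')$ particles lie in $|y|\le t'$ for each $t'\ge r$. There the Cauchy–Schwarz inequality gives

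$$
t\,\Theta_t^2\lesssim\sum_i\omega_t(y_i)\,\mathfrak b_i,\qquad\omega_t(y)=\min\Big(\frac{r+|y|}t,\frac t{|y|}\Big)^{1/2}.
$$

Since $\sum_t\omega_t\lesssim1$, the numbers $\mathcal Y_t^2=t\,\mathbb E[1_{\mathcal N\le2}\Theta_t^2]+1/t$ have sum $\lesssim B\lesssim1$.

Apply (3.6) with $F=\vartheta^2\bar X_t$, and put $\mathcal X_t^2=\mathbb E\vartheta^2|X_t|^2$. By (3.5) we have $\mathbb E\Gamma(F)\lesssim\mathcal Y_t^2/t$, and

$$
t^2|\mathbb E\Gamma(F,D_\xi\varphi)|\lesssim\mathcal Y_t^2,\qquad\mathbb E|J_tDF|+\mathbb E|FDJ_t|\lesssim t^{-1/2}(1+\mathcal X_t)\mathcal Y_t .
$$

By (2.4), $2E_N-\mathcal V=2\pi^2Q-(\mathcal V-\bar{\mathcal V})$. The right side of (2.6) is a positive quadratic form, and $h(Fg)-E_N\|Fg\|^2=\mathbb E\Gamma(F)$. Polarizing (2.6) between $g$ and $Fg$, with $\delta\asymp t^{-1/2}$, gives

$$
|\mathbb EF(\mathcal V-\bar{\mathcal V})|\lesssim e(t)\mathcal X_t+e(t)^{1/2}t^{-1/4}\mathcal Y_t .
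$$

So (3.6) yields $\mathcal X_t^2\lesssim\mathcal Y_t^2+e(t)^2$. Summation over $t$ proves (3.10).

Next let $C_0\le t\le L/C_0$, with $C_0$ a large constant. By (2.14) we may work on $\mathcal G_r$. Put $p_t=\sum_{|y_i|>t}v_i$ and

$$
\psi=t^2\big(u_t'-u_t'(0)1_{|y|\le t}\big)/\zeta,\qquad\text{so that}\qquad J_t=\sum_i\psi(y_i)a_i-c_tp_t .
$$

We have $|\psi|\lesssim t^2(t+|y|)^{-3}$. On the line, the principal value integral of $-t^2(y-it)^{-2}y^{-1}$ is $-i\pi$. Hence $\int\psi=-i\pi+O(t/L)$, and (2.15) gives $\sum\psi(y_i)=-i\pi+O(t^{-1/4}+t/L)$.

Define $\tilde B_t=\sum_{t'}\min(t/t',t'/t)^{1/2}B_{t'}$, so that $\sum_t\mathbb E\tilde B_t\lesssim1$. Use (3.4) on the shells outside $|y|\le r$, and $|a_i|\lesssim r|v_i|$ inside. This gives

$$
\sum_i\frac{t^2|a_i-\bar a_t|}{(t+|y_i|)^3}\lesssim\tilde B_t^{1/2}+t^{-1/4}(|v|+|\bar a_t|).
$$

Therefore

$$
J_t=-i\pi\bar a_t-c_tp_t+O\big(\tilde B_t^{1/2}+t^{-1/4}|v|+(t^{-1/4}+t/L)|\bar a_t|\big).\tag{3.11}
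$$

Since $|\operatorname{Im}\zeta|\lesssim|y||\zeta|/L$, the number $\operatorname{Im}\bar a_t$ is bounded by the same error. Moreover, $p_t$ is real and $c_t=1+O(t/L)$. Taking real and imaginary parts of (3.11), we obtain for large $C_0$

$$
|\bar a_t-Q|+|p_t|\lesssim|X_t|+\tilde B_t^{1/2}+t^{-1/4}(1+|v|)+t/L .
$$

Now $w_i=(a_i-Q)/\zeta_i+O(|y_i|^{-2}+1/L)$. Since $\eta_1-\eta_L$ is odd, (2.15) gives $\sum_{|y_i|>t}w_i=p_t+O(t^{-1/4})$. With (3.4) and (3.10), this bounds the part of (3.9) with $C_0\le t\le L/C_0$.

Only boundedly many scales remain. For $t<C_0$ the summand is $(1+\Gamma(\varphi))O_*(1)$. For $t>L/C_0$ it involves only particles at distance $\gtrsim L$. There (3.4) bounds it by $C(1+|\bar a_{t_*}-Q|^2+\tilde B_{t_*})$, where $t_*$ is the largest scale treated above. ∎

### 3.4. Deformations of the ground state

For a probability measure $\rho=f^2\mu$ with $f>0$, write $h(\rho)=h(f)$ and $S(\rho)=\int\log f^2\,d\rho$.

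Fix $\ell\in[1,L]$. Put $\theta(s)=\frac12$ for $s<\ell$ and $\theta(s)=1$ for $s\ge\ell$, and let $\beta=-\theta Q/\pi$. For $1\le s\le L$, define diffeomorphisms of the ring by

$$
\partial_sT_s=-\beta(s)\,\eta_s\circ T_s,\qquad T_L=\mathrm{id}.
$$

Let $\rho_s$ be the image of $\nu$ when $T_s$ is applied to every particle. This flow removes the cloud on scales above $\ell$, and half of it on scales between $s$ and $\ell$.

With $\xi_s=\int_s^L\beta(t)\eta_t\,dt$, we have

$$
\xi_s'=-\frac Q\pi\operatorname{Im}\big(\theta(s)u_s+\tfrac121_{s<\ell}\,u_\ell-u_L\big).
$$

By (2.9) and the oddness of $\eta_t$,

$$
|T_sy-y|\lesssim\min(1,|y|/s),\qquad|\xi_s'|\lesssim(s+|y|)^{-1},\qquad T_s'=1+\xi_s'+O((s+|y|)^{-2}).\tag{3.12}
$$

In particular, the bounds (3.3) on $M_s^{(k)}$ also hold at the displaced configuration $T_sy$.

Suppose $|\psi^{(k)}|\lesssim(s+|y|)^{-a-k}$ for $k\le2$, with $a=1$ or $2$. A change of variables and Lemma 1(c), with $\lambda=s^{2/3}$, give

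$$
\mathbb E\sum_i\big[\psi(T_sy_i)-\psi(y_i)\big]=-\int\psi\,\xi_s'+O(s^{-a-1/3}).\tag{3.13}
$$

If $\rho_s=e^{2\varphi_s}\mu$, then

$$
\varphi_s(T_sy)=\varphi(y)-\tfrac12\int_s^L\beta(t)(\operatorname{div}\eta_t)(T_ty)\,dt .
$$

By (2.11), $-\frac12\partial_i\operatorname{div}\eta_t=\operatorname{Re}[(\pi i+M_t)u_t'(y_i)]$. Thus $v_i^s=(\partial_i\varphi_s)(T_sy)$ satisfies

$$
v_i^s=\frac{v_i}{T_s'(y_i)}+m_s(y_i)+\varrho_i,\qquad m_s=-\pi\int_s^L\beta\,\partial_t\eta_t\,dt,\qquad|\varrho_i|\lesssim\frac{\mathcal M}{(s+|y_i|)^{3/2}} .\tag{3.14}
$$

Here $\mathcal M=1+\int_1^Lt^{-1/2}|M_t|\,dt$, which is $O_*(1)$ by (3.3). The bound on $\varrho_i$ holds because (3.12) gives

$$
|\varrho_i|\lesssim(s+|y_i|)^{-2}+\int_s^L\frac{|M_t|+1/t}{(t+|y_i|)^2}\,dt .
$$

We also have $|m_s^{(k)}|\lesssim(s+|y|)^{-k-1}$ and $\sum m_s(y_i)=O_*(s^{-1/2})$.

**Lemma 6.** *We have*

$$
h(\rho_s)=E_N+\frac{\pi Q^2}{8s}+O\Big(s^{-1-\gamma}+\frac1\ell\Big)\qquad(s\le\ell),\tag{3.15}
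$$

$$
S(\rho_1)=S(\nu)-Q^2\log L+\tfrac14Q^2\log\ell+O(\Delta).\tag{3.16}
$$

*Proof.* Write $\eta=\eta_s$. The derivative of $h$ along the flow of $\eta$ is

$$
\Pi(\rho)=\int\Big[-2\sum_i\eta'(y_i)v_i^2-2\kappa\,pD_{\eta'}\varphi+D_\eta U+\tfrac12\mathcal L\operatorname{div}\eta\Big]d\rho,
$$

where $\varphi,v,p$ are those of $\rho$. Since $\nu$ minimizes $h$, we have $\Pi(\nu)=0$. We compare $\Pi(\rho_s)$ with $\Pi(\nu)$ term by term.

By (3.14), $|v^s-v|$ has $L^2(\nu)$ norm $O(s^{-1/2})$. So the first term changes by $O(s^{-5/2})$.

For the second term, let $Y=D_{\eta'}\varphi$, and let $p^s,Y^s$ be the corresponding quantities for $\rho_s$ at $T_sy$. By (3.14) and (3.3), in $L^2(\nu)$ we have

$$
p^s-p=O(s^{-1/2}),\qquad Y^s-Y=\sum_i(\eta'm_s)(y_i)+O(s^{-5/2}),\qquad Y^s=O(s^{-3/2-\gamma}).
$$

Moreover, $\mathbb E[p\sum(\eta'm_s)(y_i)]=-\frac12\mathbb E\sum(\eta'm_s)'(y_i)=O(s^{-3})$. So this term changes by $O(s^{-2-\gamma})$.

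The third term changes by $O(s^{-3})$. This follows from (2.3), since $\|(\eta V')\circ T_s-\eta V'\|_1\lesssim s^{-3}$.

For the last term, (2.11) gives $\mathcal LM_s=-2\pi iM_s'-2M_sM_s'+\kappa M_s''$. Hence, by (3.3),

$$
\tfrac12\mathcal L\operatorname{div}u_s=-(\pi i+M_s)\mathcal LM_s-\Gamma(M_s,M_s)=-2\pi^2M_s'+O_*(s^{-2-\gamma}).
$$

This holds both at $y$ and at $T_sy$.

Applying (3.13) with $\psi=\eta'$, we conclude that $\Pi(\rho_s)=2\pi^2\int\eta_s'\xi_s'+O(s^{-2-\gamma})$. Now $\partial_sh(\rho_s)=-\beta\,\Pi(\rho_s)$ and $\partial_s\xi_s=-\beta\eta_s$. Integrating from $s$ to $L$ gives

$$
h(\rho_s)=E_N+\pi^2\int\xi_s'^2+O(s^{-1-\gamma}),
$$

and (2.10) turns this into (3.15).

For the entropy, (2.11) and (3.3) give

$$
\partial_sS(\rho_s)=\beta\int\operatorname{div}\eta_s\,d\rho_s=2\pi\beta\int\operatorname{Im}M_s\,d\rho_s+O(s^{-1-\gamma}).
$$

By (3.8), (3.13) and (2.10), the last integral is $-Q(1-\theta/2)/s$, with error $O(e(s)/s+1_{s<\ell}/\ell+1/L)$. So $\partial_sS(\rho_s)=\theta(2-\theta)Q^2/s$ with the same error. Integration gives (3.16). ∎

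**Lemma 7.** *We have $S(\nu)\le Q^2\log L+O(\Delta)$.*

*Proof.* Take $\ell=1$. By (3.16) it suffices to show that $S(\rho_1)\lesssim\Delta$. Write $\tilde v=v^1$.

On the simplex $0<y_1<\dots<y_N<L$, the density of $\mu$ is $e^{-\Phi}$ with $\Phi$ convex. Its Hessian form is $2\sum_{i<k}(x_i-x_k)^2/\sigma(y_i-y_k)^2$. Let $y$ have law $\rho_1$, let $y'$ be its image under the Brenier map to $\mu$, and put $x=y-y'$. The transport inequality of [18] reads

$$
S(\rho_1)\le\mathbb E\big[2\,\tilde v\cdot x-\mathcal D\big],\qquad\mathcal D=\Phi(y')-\Phi(y)-\nabla\Phi(y)\cdot(y'-y).\tag{3.17}
$$

To recall its proof, take the logarithm of the Monge–Ampère equation, use $\log\det A\le\operatorname{tr}(A-1)$, and integrate by parts. The boundary term has the right sign because the simplex is convex.

Let $I_j=\{i:\min(i,N+1-i)\le2^j\}$, where $j\ge0$ runs until $I_j$ contains all labels, and let $I_{-1}=\emptyset$. Consider the arc through the origin that just contains the particles of $I_j$, taken to be the whole ring for the last $j$. Let $R_j$ be the larger of its lengths for $y$ and for $y'$. Then $|x_i|\le R_j$ on $I_j$. By (3.12) and (2.14), which also holds for $V=0$, the probability that $R_j>t$ is $O(t^{-k})$ for every $k$, once $t\ge C2^j$.

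Let $\bar x_j$ be the average of $x$ over $I_j$, and put

$$
d_j^2=\sum_{i\in I_j\setminus I_{j-1}}(x_i-\bar x_{j-1})^2,\qquad Y_j=2^j\sum_{i\in I_j\setminus I_{j-1}}\tilde v_i^2+\Big(\sum_{i\notin I_j}\tilde v_i\Big)^2 .
$$

Taylor's formula gives $\mathcal D\gtrsim\sum_{j\ge1}2^jd_j^2/R_j^2$. Since $|\bar x_j-\bar x_{j-1}|\lesssim2^{-j/2}d_j$, summation by parts in $j$ gives

$$
|\tilde v\cdot x|\lesssim Y_0^{1/2}R_0+\sum_{j\ge1}Y_j^{1/2}\,2^{-j/2}d_j .
$$

If $R_j\le C2^j$, the $j$th term is absorbed by the $j$th term of $\mathcal D$ at the cost $O(Y_j)$. Otherwise it is $\lesssim Y_j+R_j^2$. The tail bound on $R_j$ now gives $S(\rho_1)\lesssim1+\sum_j\mathbb EY_j$.

It remains to bound the $Y_j$, which we express through the undeformed configuration, of law $\nu$. Here $m_1=-Q(\eta_1-\eta_L)$, so (3.14) gives

$$
|\tilde v_i-w_i|\lesssim\frac{|v_i|}{1+|y_i|}+\frac{\mathcal M}{(1+|y_i|)^{3/2}} .
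$$

Always $Y_j\le2^j(1+\Gamma(\varphi))O_*(1)$. We may therefore take $j$ large and work on $\mathcal G_r$ with $r=2^{j/2}$. On this event the particles of $I_j\setminus I_{j-1}$ lie in $2^{j-3}<|y|\le2^{j+3}$. The complement of $I_j$ differs from $\{i:|y_i|>2^j\}$ only by particles in this region. Thus $Y_j$ is bounded by a constant times the summand of (3.9) with $t=2^j$, plus $C2^{-j}(|v|^2+\mathcal M^2)$. Lemma 5 completes the proof. ∎

### 3.5. The lower bound

Let $\rho(t)=f_t^2\mu$, $0\le t\le\tau$, be a path of smooth positive probability measures transported by a velocity field $\mathbf b_t$. Then

$$
\log G_N(\tau)\ge-\tfrac12S(\rho(0))-\tfrac12S(\rho(\tau))-\int_0^\tau\Big[h(\rho(t))+\tfrac14\int|\mathbf b_t|^2d\rho(t)\Big]dt .\tag{3.18}
$$

Indeed, put $k_t=\log(e^{-tH}1/f_t)$. Integration by parts gives

$$
\frac d{dt}\int k_t\,d\rho(t)=-h(\rho(t))+\int\big[\Gamma(k_t)+\mathbf b_t\cdot\nabla k_t\big]d\rho(t),
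$$

and the last integrand is at least $-|\mathbf b_t|^2/4$. At $t=0$ we have $\int k_0\,d\rho(0)=-\frac12S(\rho(0))$. At $t=\tau$, Jensen's inequality gives $\log G_N(\tau)\ge\int k_\tau\,d\rho(\tau)-\frac12S(\rho(\tau))$. This proves (3.18).

Choose $\ell=\min(\tau,L)$ and $\rho(t)=\rho_{s(t)}$, where

$$
s(t)=\min\big(1+2\pi t,\;1+2\pi(\tau-t),\;\ell\big).
$$

By Lemmas 6 and 7, the entropy terms in (3.18) are at least $-\frac14Q^2\log\ell-O(\Delta)$.

While $s(t)<\ell$, the velocity of particle $i$ is $\pm Q\eta_s(y_i)$. By Lemma 1(c), (3.13) and (2.10), the kinetic term is $\pi Q^2/(8s)+O(s^{-4/3}+1/L)$. Add (3.15) and use $|dt|=ds/2\pi$. Each of the two ramps then costs $\frac18Q^2\log\ell+O(1)$ in excess of the energy $E_N$.

On the plateau $s=\ell$, the excess energy is $O(1/\tau)$ if $\ell=\tau$, and zero if $\ell=L$. Altogether,

$$
\log G_N(\tau)\ge-\tau E_N-\tfrac12Q^2\log\ell-O(\Delta).
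$$

### 3.6. The upper bound

Keep $\ell=\min(\tau,L)$. We may assume $\ell>s_0$, since $G_N(\tau)\le e^{-\tau E_N}$. Let $b=\pi Q$ and $s=s_0+2\pi t$. Define

$$
A_t=-\frac b{2\pi}\int_s^\ell\operatorname{Im}M_{s'}\,ds'\quad(s\le\ell),\qquad A_t=0\quad(s>\ell).
$$

In particular $A_{\tau/2}=0$. With $f_t=e^{A_t}e^{-tH}1$, we have $G_N(\tau)=\|f_{\tau/2}\|^2$ and

$$
\frac d{dt}\log\|f_t\|\le-\inf\operatorname{spec}\big(H-\Gamma(A_t)-\dot A_t\big).
$$

For $s<\ell$,

$$
\dot A_t=b\operatorname{Im}M_s,\qquad\Gamma(A_t)=\frac{b^2}{4\pi^2}\Big[\sum_i(\eta_s-\eta_\ell)^2(y_i)+\kappa(\operatorname{Re}M_s-\operatorname{Re}M_\ell)^2\Big].
$$

Bound the last square by $2(\operatorname{Re}M_s)^2+2|M_\ell|^2$. Apply Lemma 1(a) to $|M_\ell|^2$ and to the sum, and note that $\int(\eta_s-\eta_\ell)^2=\pi/(2s)+O(1/\ell)$. With $\delta_s=C(s^{-4/3}+1/\ell)$, we obtain

$$
H-E_N-\Gamma(A_t)-\dot A_t\ge(1-\delta_s)(H-E_N)+W-\frac{b^2}{8\pi s}-\delta_s,
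$$

where $W$ has the form (2.12). Lemma 4, applied to $W/(1-\delta_s)$, bounds the right side below by

$$
\frac{bQ}s-\frac{b^2}{4\pi s}-O\Big(\frac{e(s)}s+\frac1\ell\Big)=\frac{3\pi Q^2}{4s}-O\Big(\frac{e(s)}s+\frac1\ell\Big).
$$

Hence $\log\|f_{\tau/2}\|\le\log\|f_0\|-\frac12\tau E_N-\frac38Q^2\log\ell+O(\Delta)$.

It remains to bound $\|f_0\|$. For a real smooth function $\psi$ of mean zero, $\int e^{\sum\psi(y_i)}d\mu$ is a Toeplitz determinant. These determinants increase to Szegő's limit $\exp\sum_{k\ge1}k|\hat\psi_k|^2$; see [22, Chaps. 2 and 6]. For $2A_0$ the Fourier coefficients are

$$
\hat\psi_k=-\frac Q{2k}\big(e^{-2\pi ks_0/L}-e^{-2\pi k\ell/L}\big).
$$

So $\log\|f_0\|\le\frac18Q^2\log\ell+O(1)$, and

$$
\log G_N(\tau)\le-\tau E_N-\tfrac12Q^2\log\ell+O(\Delta).
$$

This completes the proof of the Proposition.

## 4. Results in the thermodynamic limit

We now restore the density $n$. The constants above are locally uniform in $n$, and $Q_N=\partial E_N/\partial E_F$.

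We first include the contact potential. Approximate $2c\,\delta$ by $\iota^{-1}V(y/\iota)$, with $V$ smooth and $\int V=2c$. The norms on which our constants depend do not change as $\iota\to0$. The splitting that proved (2.3) also gives

$$
|n_f(y)-n_f(0)|\lesssim|y|^{1/2}\big(\mathcal E(f)+\|f\|^2\big).
$$

The Hamiltonians therefore converge in the norm resolvent sense, uniformly in $N$. At fixed $N$, the energies are semiconcave in $n$ and converge to a smooth function, so their derivatives converge locally uniformly. Thus (2.5) for the contact potential implies (2.5) for its approximants, with $\varepsilon+o(1)$ in place of $\varepsilon$. Letting $\iota\to0$ extends the Proposition to the contact potential.

Next we show that $G(\tau)=\lim_NG_N(\tau)$ exists. By the uniform approximation above, it suffices to treat smooth $V$. Expand the Feynman–Kac formula for (2.2) in powers of $U$. By Hölder's inequality, the $m$th term is at most $\tau^m\int|U|^md\mu/m!$. These bounds have uniformly small tails, because particle counts in the determinantal process $\mu$ have all exponential moments bounded uniformly in $N$. For fixed $m$ and distinct times, Wick's theorem expresses the correlation function through a determinant of free propagators, averaged over the Brownian motion of the impurity. The propagators are Riemann sums and converge boundedly. Dominated convergence gives the limit $G$, which is the Laplace transform of $\mathsf A=\lim\mathsf A_N$.

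We can now state the main result.

**Theorem.** *Let $\kappa>0$, and let $V$ be a real smooth function of compact support or $2c\,\delta$ with $c\in\mathbb R$. The limit $E(n)=\lim_NE_N(n)$ exists for all $n>0$ and is differentiable except at countably many points. Where it is differentiable, put*

$$
Q=\frac{\partial E}{\partial E_F},\qquad\alpha=\frac{Q^2}2 .
$$

*(i) At every density where $E$ is differentiable, $\log Z_N/\log N\to-\alpha$.*

*(ii) For almost every density, $\mathsf A$ is supported in $[E,\infty)$, and there is $C<\infty$ such that*

$$
C^{-1}\tau^{-\alpha}\le e^{\tau E}G(\tau)\le C\tau^{-\alpha}\qquad(\tau\ge1),\tag{4.1}
$$

$$
C^{-1}\omega^\alpha\le\mathsf A([E,E+\omega])\le C\omega^\alpha\qquad(0<\omega\le1).\tag{4.2}
$$

*Proof.* The functions $E_N$ are locally uniformly Lipschitz and semiconcave. Take any subsequence along which they converge locally uniformly, with limit $\tilde E$. Let $K_N(n)$ be the least $K$ for which (2.5), rescaled to density $n$, holds with $\varepsilon=0$.

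The integrals of $|E_N''|$ over compact intervals are bounded uniformly in $N$. Also $K_N$ is bounded by a constant times the local Hardy–Littlewood maximal function of $|E_N''|$. On a compact interval, the set where $K_N>K$ therefore has measure $O(1/K)$. By Fatou's lemma, $\liminf K_N(n)<\infty$ along the subsequence for almost every $n$.

Take such an $n$ at which $\tilde E$ is differentiable. Semiconcavity gives $E_N'(n)\to\tilde E'(n)$. Pass to the limit in (2.7) along a further subsequence on which $K_N(n)$ is bounded. This proves (4.1) with $\tilde E$ in place of $E$.

In particular, $\tilde E(n)=-\lim_\tau\tau^{-1}\log G(\tau)$ for almost every $n$. All subsequential limits are continuous, so they coincide. Hence $E$ exists and is locally semiconcave, and (4.1) holds.

Put $\tilde G=e^{\tau E}G$. Since $\tilde G(\tau)$ is bounded for $\tau\ge1$, the measure $\mathsf A$ is supported in $[E,\infty)$. For $\Lambda>0$,

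$$
\mathsf A([E,E+1/\tau])\le e\,\tilde G(\tau),\qquad\tilde G(\tau)\le\mathsf A([E,E+\Lambda/\tau])+e^{-\Lambda/2}\tilde G(\tau/2).
$$

For a large constant $\Lambda$, these inequalities and (4.1) give (4.2).

Finally, let $E$ be differentiable at $n$, and let $\varepsilon>0$. By semiconcavity, $E_N'$ is within $\varepsilon/2$ of $E'(n)$ on a fixed neighbourhood of $n$ for all large $N$. So (2.5) holds with some $K$ independent of $N$. Letting $\tau\to\infty$ in (2.7) gives

$$
\big|\log Z_N+\tfrac12Q_N^2\log N\big|\lesssim1+K^2+\varepsilon\log N .
$$

Divide by $\log N$, let $N\to\infty$, and then let $\varepsilon\to0$. This proves (i). ∎

Two limiting cases provide checks.

For equal masses and a contact potential, McGuire's energy [2] gives $Q=(2/\pi)\arctan(c/2\pi n)$; see [4, Eq. (46)]. Hence

$$
\alpha=\frac2{\pi^2}\arctan^2\frac c{2\pi n},
$$

which is the Bethe Ansatz exponent of [3, 5]. For $c>0$, (4.1) then describes the zero-momentum component, at imaginary time, of the Green's function computed in [1].

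For a static contact impurity, $\kappa=0$, the known exponent is $(\delta_F/\pi)^2$, where $\delta_F$ is the phase shift at the Fermi energy. In that case $|Q|=|\delta_F|/\pi$, so the exponent is twice $Q^2/2$ and the Theorem fails. This agrees with the discontinuity at infinite mass found in [8, 9]. In our proof, the recoil energy is what bounds the term $p^2$ in (3.2).

## 5. Conclusion

We have determined the zero-momentum edge exponent of a mobile impurity in a one-dimensional ideal Fermi gas, for every finite mass and for short-range interactions of any strength.

First, the result derives the relation of [10, 11] between an edge exponent and the threshold energy, at zero momentum, from a microscopic Hamiltonian that need not be integrable. The mass and the potential enter the exponent only through $\partial E/\partial E_F$. The same exponent governs the Green's function, the spectral function and the residue.

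Second, the bounds (4.1) and (4.2) exclude logarithmic corrections. The estimate (2.7) also describes the crossover at $\tau\asymp N$ in a finite system, from the power law in time to the power law in size.

Third, some questions remain open. We have not computed the amplitude of the power law or removed the exceptional densities. We have not obtained pointwise asymptotics in real time. Our argument also uses positivity of the ground state, so the momentum dependence of the exponent predicted in [10–13] is not covered.

## Appendix. Summation formulas

We prove (2.11) and Lemma 1. By definition,

$$
\operatorname{div}\xi=\sum_i\xi'(y_i)+\frac\pi L\sum_{i\ne j}\big(\xi(y_i)-\xi(y_j)\big)\cot\frac{\pi(y_i-y_j)}L .
$$

The function $f=u_z+i\pi/L$ equals $(\pi/L)\cot(\pi(y-z)/L)$. By the addition formula for the cotangent, the $(i,j)$ term for $\xi=u_z$ is $-\pi^2/L^2-f(y_i)f(y_j)$, and this includes the terms with $i=j$. The sum is $-\pi^2-(M+i\pi)^2$, which is (2.11).

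Write $M=M(z)$ and $u=u_z$. Since $\operatorname{Im}M\ge-\pi$, we have $|M+2\pi i|\ge\max(\pi,|M|)$. Multiply (2.11) by $f^2\bar M\,\overline{(M+2\pi i)}/|M+2\pi i|$, where $f$ is now any real symmetric function, and integrate by parts. Using (2.9), we get

$$
I:=\int|M|^2(1+|M|)f^2d\mu\lesssim\int|f||M||D_uf|\,d\mu+t^{-2}\int(1+|M|)f^2d\mu .\tag{A.1}
$$

Also $|D_uf|^2\lesssim t^{-1}(1+|M|)|\nabla f|^2$. Young's inequality therefore gives

$$
I\lesssim t^{-1}\mathcal E(f)+t^{-2}\|f\|^2 .\tag{A.2}
$$

To compare sums with integrals, let $P_\lambda$ be the Poisson kernel and $K_\lambda=2P_\lambda-P_{2\lambda}$. This kernel has integral one and decays as $y^{-4}$. The difference $\sum(K_\lambda*\psi)(y_i)-\int\psi$ equals

$$
\frac1\pi\int\psi(x)\operatorname{Im}\big(2M(x+i\lambda)-M(x+2i\lambda)\big)dx .
$$

Moreover, $|\psi-K_\lambda*\psi|\lesssim\lambda P_\lambda*|d\psi|$. Hence

$$
\Big|\sum\psi(y_i)-\int\psi\Big|\lesssim\int|\psi(x)|\big(|M(x+i\lambda)|+|M(x+2i\lambda)|\big)dx+\lambda\int\big(1+|M(x+i\lambda)|\big)|d\psi(x)| .\tag{A.3}
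$$

Part (a) of Lemma 1 follows from (A.2) and (A.3).

By (a), $|W|\lesssim s^{-1/2}(\mathcal E+1)$ as quadratic forms. With (2.3) this gives $|E_W-E_N|\lesssim s^{-1/2}$ and $h(g)-E_N\lesssim s^{-1/2}$. It also gives

$$
\mathcal E(fg)\lesssim\langle fg,(H+W-E_W)fg\rangle+\|fg\|^2=\mathbb E\big[\Gamma(f)+|f|^2\big].\tag{A.4}
$$

Since $g^2|f|^2\Gamma(\varphi)\le2\Gamma(fg)+2g^2\Gamma(f)$, this proves (b).

For (c), let $\mathfrak m_k=\mathbb E|M|^{2k}$. Apply (A.2) and (A.4) to $|M|^kg$, and use $\Gamma(M)\lesssim t^{-2}(1+|M|)^2$. This gives $\mathfrak m_1\lesssim1/t$ and

$$
\mathfrak m_{k+1}\lesssim_kt^{-1}\big(\mathfrak m_k+t^{-2}\mathfrak m_{k-1}\big).
$$

By induction, $\mathfrak m_k\lesssim_kt^{-k}$. The weight $\Gamma(\varphi)$ is inserted by (2.13). The second assertion of (c) follows from (A.3) and Minkowski's inequality.

For (d), take $f=g$ in (A.1) and split $D_u\varphi$ at $|y_i|=R$:

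$$
|D_u\varphi|\lesssim\frac{O_*(R^{1/2})}t\,|v|+\Big(\frac{1+|M|}t\sum_{|y_i|>R}v_i^2\Big)^{1/2}.
$$

Then $I\lesssim I^{1/2}(R/t^2+\mathcal F_R/t)^{1/2}+t^{-2}$, which proves (d).
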